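\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{examples}[lemma]{Examples}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{remarks}[lemma]{Remarks}
\renewcommand{\labelenumi}{(\roman{enumi})}

\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\AH}{AH}
\DeclareMathOperator{\rk}{rk}
\newcommand{\R}{\mathrm{R}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
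\newcommand{\EE}{\mathbb{E}}
\newcommand{\Er}{\mathbb{E}_{\mathrm{rat}}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\MM}{\mathscr{M}}
\newcommand{\Al}{\mathscr{A}}
\newcommand{\WW}{\mathscr{W}}
\newcommand{\kp}{k^{1/p^\infty}}
\newcommand{\sm}{\mathrm{sm}}

\title{A classification of commutative pseudo-reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the commutative pseudo-reductive groups over an arbitrary field of characteristic $p$. Up to \'etale isogenies of $p$-power degree, those with a given split maximal torus correspond to the finitely generated submodules of one explicit module of Witt vectors; the isogenies contribute one further finite parameter. For $p\geq 5$ we deduce a classification of all pseudo-split pseudo-reductive groups by enriched root data. For every $p$ we compute the dimensions of their irreducible modules in terms of those for a Levi subgroup.
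\end{abstract}
\maketitle

\section{Introduction}

Let $k$ be a field of characteristic $p>0$. A smooth connected affine $k$-group is pseudo-reductive if it has no non-trivial smooth connected normal unipotent $k$-subgroup. The structure theorems of \cite{CGP15} and \cite{CP16} assemble such groups from semisimple groups, from exceptional groups in characteristics $2$ and $3$ such as those built in \cite{BRSS24}, and from one more ingredient: a commutative pseudo-reductive group, which becomes a Cartan subgroup. This last ingredient is left arbitrary, and its classification has been regarded as intractable; see \cite[Introduction]{CGP15} and \cite[\S9]{Tot13}. The same groups are the unknown factor in the formula of \cite{BS22} for the dimensions of irreducible modules. The aim of this paper is to classify them, over every field.

The answer is phrased in terms of Witt vectors. The group $W(\kp)/W(k)$ carries the Frobenius, the Verschiebung and multiplication by Teichm\"uller representatives of elements of $k$. These operators generate a ring $\Er$ under sums, products and geometric series. Let $\WW$ be the $\Er$-submodule generated by the Teichm\"uller representatives of elements of $\kp$. Our main result, Theorem \ref{main}, is an equivalence of categories
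\[
\left\{\begin{array}{c}\text{pseudo-split commutative}\\ \text{pseudo-reductive $k$-groups $C$}\end{array}\right\}
\ \simeq\
\{\text{triples }(Y,N,\Pi)\}.
\]
Here $Y$ is a lattice, $N$ is a finitely generated submodule of $Y\otimes\WW$, and $\Pi$ is a finite Galois-stable group of Artin--Schreier--Witt classes on a unipotent group constructed from $N$. Nothing more is asked of $N$ or $\Pi$; in particular, every finite list of elements of $Y\otimes \WW$ defines a group. The parameter $\Pi$ vanishes exactly when $C(k_s)$ has no element of order $p$. Groups that are not pseudo-split are obtained by adding a Galois action on $Y$.

The closest earlier work is that of Totaro \cite[\S9]{Tot13}, who studies these groups as extensions of a unipotent group by a torus, and determines which one-dimensional unipotent groups occur. Schoeller \cite{Sch72} and Takeuchi \cite{Tak75} extended Dieudonn\'e theory to imperfect fields, and Takeuchi's anti-equivalence covers all commutative affine group schemes. In such a theory smoothness and pseudo-reductivity remain conditions to be tested on a module, and we do not use it. Instead we embed the Cartier module of $C$ in that of a Weil restriction of a torus, using the map $i_C$ of \cite{CGP15}. The work lies in recognising which Cartier submodules come from algebraic groups.

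The paper is arranged as follows.

In Section \ref{setup} we study the $p$-typical curves on a commutative unipotent group whose coordinates are algebraic power series. They satisfy a form of Nakayama's lemma over $\Er$. A congruence for the Artin--Hasse exponential then identifies $\WW$ with the module of all such curves on the groups $\R_{K/k}(\Gm)/\Gm$.

In Section \ref{defnc} we construct a group from each triple and prove the classification. We read off the dimension of the group, the field of definition of its geometric unipotent radical and whether it is of minimal type. The examples include all groups of dimension two and the Cartan subgroups of the groups of type $BC_n$.

In Section \ref{rootdata} we combine this with the main theorem of \cite{CGP15}. For $p\geq5$ the outcome is an analogue of Chevalley's classification: pseudo-split pseudo-reductive groups correspond to root data equipped with a pair $(N,\Pi)$ that satisfies one condition for each root.

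Section \ref{irreps} returns to arbitrary $p$. It computes the commutative factor in the dimension formula of \cite{BS22} for every pseudo-split pseudo-reductive group, extending the case of products of rank one groups in \cite[Thm.~4.2]{BRSS24}.

\section{Set-up}\label{setup}

Throughout, $k$ is a field of characteristic $p>0$, with separable closure $k_s$, algebraic closure $\bar k$ and perfect closure $\kp$. The letter $K$ denotes a finite extension of $k$ inside $\kp$. A $k$-group is an affine $k$-group scheme of finite type, and $\R_{K/k}$ is Weil restriction. We put
\[Q_K:=\R_{K/k}(\Gm)/\Gm ,\]
a smooth connected commutative unipotent group with Lie algebra $K/k$.

Every $k$-group $Z$ has a largest smooth closed subgroup $Z^{\sm}$, which has the same points as $Z$ in every separable extension of $k$ \cite[Lem.~C.4.1]{CGP15}. Since $k((z))/k$ is separable, $Z^{\sm}(k[[z]])=Z(k[[z]])$.

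\subsection{Cartier modules}
We use $p$-typical Cartier theory, for which see \cite{Zin84} or \cite{Haz78}. The Cartier ring $\EE$ of $k$ consists of the series $\sum_{m,n\geq0}\bV^m[a_{mn}]\bF^n$, with $a_{mn}\in k$, in which each $m$ occurs in only finitely many non-zero terms. We have
\[\bF\bV=\bV\bF=p,\qquad \bF[a]=[a^p]\bF,\qquad [a]\bV=\bV[a^p],\qquad [a][b]=[ab].\]
So $\bV\EE$ and $\EE\bF^n$ are two-sided ideals, and $1-x$ has inverse $\sum x^m$ whenever $x\in\bV\EE$.

Let $G$ be a smooth commutative $k$-group, written additively, and $\hat G$ its formal completion. A \emph{curve} on $G$ is a point $c(z)\in G(k[[z]])$ with $c(0)=0$. The $p$-typical curves form a left $\EE$-module $\MM(G)$, functorial in $\hat G$, in which $(\bV c)(z)=c(z^p)$ and $([a]c)(z)=c(az)$. We need the following standard facts.
\begin{itemize}
\item[(C1)] The operator $\bV$ is injective on $\MM(G)$, and taking tangent vectors identifies $\MM(G)/\bV\MM(G)$ with $\Lie(G)$. The functor $\MM$ takes short exact sequences of smooth groups to short exact sequences. If $p^n$ kills $G$, then $\bF^n$ kills $\MM(G)$, because $\bV^n\bF^n=p^n$.
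\item[(C2)] Let $W_n$ be the group of Witt vectors of length $n$, and $\gamma_n(z):=(z,0,\dots,0)$. Then $\MM(W_n)=\EE\gamma_n\cong\EE/\EE\bF^n$, and $\bF^i\gamma_n$ is the $i$th coordinate axis. If $c\in\MM(G)$ and $\bF^nc=0$, there is a unique homomorphism $\varphi_c:\hat W_n\to\hat G$ taking $\gamma_n$ to $c$, namely
\[\varphi_c(x_0,\dots,x_{n-1})=\sum_i(\bF^ic)(x_i).\]
\item[(C3)] Let $\AH(z):=\exp\bigl(\sum_{i\geq0}z^{p^i}/p^i\bigr)\in\Z_{(p)}[[z]]$. Sending $(w_0,w_1,\dots)$ to $\prod_i\AH(w_iz^{p^i})$ identifies $W(K)$, with its usual operators, with $\MM(\R_{K/k}(\Gm))$. Hence $\MM(Q_K)=W(K)/W(k)$.
\item[(C4)] Every curve on $G$ is uniquely of the form $\sum_{p\nmid m}c_m(z^m)$ with $c_m\in\MM(G)$.
\end{itemize}

\begin{defn}
Let $\Er$ be the smallest subring of $\EE$ that contains $\bF$, $\bV$ and all $[a]$ with $a\in k$, and contains $(1-x)^{-1}$ for every $x\in\Er\cap\bV\EE$. Let $\WW_K$ be the $\Er$-submodule of $W(K)/W(k)$ generated by the classes of the Teichm\"uller representatives $[\theta]$ for $\theta\in K$. Finally put
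\[\WW:=\bigcup_K\WW_K\subseteq W(\kp)/W(k).\]
\end{defn}

\subsection{Algebraic curves}
A series in $k[[z_1,\dots,z_r]]$ is \emph{algebraic} if it is algebraic over $k(z_1,\dots,z_r)$. Call a map between formal completions of smooth affine varieties at $k$-points algebraic if it pulls regular functions back to algebraic series in \'etale local coordinates. Equivalently, it comes from a map of Henselisations. Composites of algebraic maps are algebraic, and so is the inverse of an algebraic isomorphism.

Write $\Al(G)\subseteq\MM(G)$ for the subgroup of algebraic $p$-typical curves. It is functorial in $G$. A curve on a smooth closed subgroup of $G$ is algebraic there if and only if it is algebraic on $G$. An \'etale isogeny induces a bijection on $\Al$, since it is finite and is an isomorphism on formal completions.

The rest of this section proves the following.

\begin{prop}\label{curves}
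Let $U$ be a smooth connected commutative unipotent $k$-group.
\begin{enumerate}
\item $\Al(U)$ is an $\Er$-submodule of $\MM(U)$, and $\Al(U)/\bV\Al(U)=\Lie(U)$.
\item A submodule of $\Al(U)$ which maps onto $\Lie(U)$ is equal to $\Al(U)$. In particular, $\Al(U)$ is generated by $\dim U$ elements.
\item We have $\Al(Q_K)=\WW_K$. Hence $\WW\cap\bigl(W(K)/W(k)\bigr)=\WW_K$.
\end{enumerate}
\end{prop}

We begin by turning algebraic formal homomorphisms into honest ones.

\begin{lemma}\label{graph}
Let $G$ and $H$ be smooth connected commutative $k$-groups and $\varphi:\hat G\to\hat H$ an algebraic homomorphism. Then the Zariski closure $P\subseteq G\times H$ of the graph of $\varphi$ is a smooth connected subgroup, the projection $P\to G$ is an \'etale isogeny, and $\hat P$ is the graph of $\varphi$.
\end{lemma}

\begin{proof}
Let $z=(z_1,\dots,z_r)$ be \'etale coordinates on $G$ at the identity. By definition, $k[P]$ is the image of $k[G\times H]$ in $k[[z]]$. The ring $k[P]\otimes k[P]$ injects into $k[[z,z']]$ and $\varphi$ is a homomorphism, so $P$ is a subgroup. For each finite extension $k'/k$ the ring $k[P]\otimes k'\subseteq k'[[z]]$ is a domain, so $P$ is smooth and connected. As $\varphi$ is algebraic, $\dim P=r$. Finally, $P\to G$ has a formal section, so it is surjective, hence bijective, on Lie algebras.
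\end{proof}

\begin{lemma}\label{module}
For $U$ as in Proposition \ref{curves}, $\Al(U)$ is stable under $\Er$, and $\Al(U)\cap\bV\MM(U)=\bV\Al(U)$.
\end{lemma}

\begin{proof}
A series $g(z)$ is algebraic if and only if $g(z^p)$ is. This gives the second claim and stability under $\bV$. Since $\bV\bF c=pc$, it also gives stability under $\bF$. Stability under $[a]$ is clear. In particular, if $c\in\Al(U)$ and $p^n$ kills $U$, then the homomorphism $\varphi_c:\hat W_n\to\hat U$ of (C2) is algebraic.

Let $\EE'$ be the set of $f\in\EE$ such that $f\gamma_n$ is algebraic for all $n$. For $f\in\EE'$ and $c\in\Al(U)$, the curve $fc=\varphi_c(f\gamma_n)$ is algebraic. So $\EE'$ preserves $\Al(U)$. Taking $U=W_n$ shows that $\EE'$ is a subring, and it contains $\bF$, $\bV$ and the $[a]$. If $f\in\EE'\cap(1+\bV\EE)$, then $\varphi_{f\gamma_n}$ is an algebraic automorphism of $\hat W_n$ with inverse $\varphi_{f^{-1}\gamma_n}$. Hence $f^{-1}\gamma_n$ is algebraic. We conclude that $\Er\subseteq\EE'$.
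\end{proof}

The ring $\EE/\EE\bF=\MM(\Ga)$ consists of the series $f=\sum\bV^m[a_m]$. The curve $f\gamma_1$ is the additive series $f(z)=\sum a_mz^{p^m}$, and the product $fg$ corresponds to $g(f(z))$. Let $\Lambda$ be the image of $\Er$ in this ring.

\begin{lemma}\label{lambda}
We have $\Al(\Ga)=\Lambda$. The ring $\Lambda$ is local, with maximal ideal $\bV\Lambda$ and residue field $k$.
\end{lemma}

\begin{proof}
Lemma \ref{module} gives $\Lambda\subseteq\Al(\Ga)$. Conversely, let $f\in\Al(\Ga)$, and let $P\subseteq\Ga^2$ be the closure of its graph. The quotient $\Ga^2/P$ is split unipotent of dimension one, hence is $\Ga$. So $P$ is defined by an equation $s(y)=r(x)$ with $r,s$ additive polynomials. As $P$ is \'etale over the $x$-line, $s'(0)\neq0$, so $s$ is a unit of $\Lambda$. From $s(f(z))=r(z)$ we get $f=rs^{-1}\in\Lambda$.

If $f'(0)\neq0$, then $r'(0)\neq 0$, so $f$ is a unit of $\Lambda$. The elements with $f'(0)=0$ form the ideal $\bV\Lambda$, by Lemma \ref{module}.
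\end{proof}

The proof shows that $\sum\bV^m[a_m]$ lies in $\Lambda$ if and only if there are $c_1,\dots,c_l\in k$ with
\begin{equation}\label{recurrence}
a_m=c_1a_{m-1}^p+\dots+c_la_{m-l}^{p^l}\quad\text{for all large }m.
\end{equation}
This kind of use of additive polynomials goes back to Ore \cite{Ore33}.

\begin{proof}[Proof of Proposition \ref{curves}(i) and (ii)]
We make a preliminary observation. Let $H'\subseteq H$ be smooth connected commutative unipotent groups.
\begin{itemize}
\item[($*$)] If a submodule $N\subseteq\Al(H)$ maps onto both $\Lie(H)$ and $\Al(H/H')$, then $N\cap\Al(H')$ maps onto $\Lie(H')$.
\end{itemize}
Indeed, let $c\in N$ have tangent vector $v\in\Lie(H')$. Its image in $\Al(H/H')$ has zero tangent vector. By Lemma \ref{module} and the hypothesis, this image is also the image of $\bV c'$ for some $c'\in N$. Then $c-\bV c'$ lies in $N\cap\Al(H')$ and has tangent vector $v$.

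Now let $N\subseteq\Al(U)$ map onto $\Lie(U)$. We show $N=\Al(U)$ by induction on the exponent of $U$. The smooth connected group $U/pU$ is killed by $p$, so it has an \'etale isogeny onto some $\Ga^d$ \cite[Lem.~B.1.10]{CGP15}. Thus $\Al(U/pU)\cong\Lambda^d$. By Lemma \ref{lambda} and Nakayama's lemma, $N$ maps onto $\Al(U/pU)$. By ($*$) and induction, $N$ contains $\Al(pU)$, which is the kernel of $\Al(U)\to\Al(U/pU)$. So $N=\Al(U)$.

It remains to see that $\Al(U)\to\Lie(U)$ is surjective. Over $\kp$, and hence over some $K$, the group $U$ embeds in some $W_n^m$ \cite[V, \S1, 2.5]{DG70}. So $U$ is a closed subgroup of $H:=\R_{K/k}(W_n^m)$. The curves $(\bF^i\gamma_n)(az)$, for $a\in K$, in the various factors show that $\Al(H)$ maps onto $\Lie(H)$. Its image in $\Al(H/U)$ therefore maps onto $\Lie(H/U)$, and so is the whole of $\Al(H/U)$ by the previous paragraph. Now apply ($*$) with $N=\Al(H)$ and $H'=U$.
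\end{proof}

\subsection{The Artin--Hasse curves}
Part (iii) rests on a congruence.

\begin{lemma}\label{artinhasse}
Let $q$ be a power of $p$, and write
\[\frac{\AH((1+x)z)}{\AH(z)}\equiv\sum_{j<q}e_j(z)x^j \pmod{p,\,x^q},\qquad e_j(z)\in\Fp[[z]].\]
Then each $e_j$ is algebraic over $\Fp(z)$.
\end{lemma}

\begin{proof}
Let $R:=\Z_{(p)}[x]/(x^q)$, and let $\varepsilon(z)\in R[[z]]$ be the left-hand side. Then $\log\varepsilon(z)=\sum_{i\geq0}b_iz^{p^i}$, where
\[b_i=\frac{(1+x)^{p^i}-1}{p^i}=\sum_{0<j<q}\frac1j\binom{p^i-1}{j-1}x^j.\]
The $b_i$ converge $p$-adically, so there is $i_0$ with $b_i-b_{i-1}\in p^2R$ for $i>i_0$. With $b_{-1}:=0$ we have
\[\frac{\varepsilon(z)}{\varepsilon(z^p)}=\exp\Bigl(\sum_{i\leq i_0}(b_i-b_{i-1})z^{p^i}\Bigr)\cdot\exp\Bigl(\sum_{i>i_0}(b_i-b_{i-1})z^{p^i}\Bigr).\]
The second factor lies in $1+pR[[z]]$, so the first, $h$ say, lies in $R[[z]]$. As $x$ is nilpotent and divides every $b_i$, the series $h$ is a polynomial in $z$, congruent to $1$ modulo $x$. Reduce modulo $p$ and use $e_j(z^p)=e_j(z)^p$ to get
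\[\sum e_jx^j=h\cdot\sum e_j^px^j.\]
Thus $e_0=1$ and $e_j-e_j^p\in\Fp[z,e_1,\dots,e_{j-1}]$ for $j\geq 1$. The lemma follows by induction on $j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{curves}(iii)]
Let $\theta\in K^\times$. We claim that the curve $[\theta]=\AH(\theta z)$ on $Q_K$ is algebraic. This may be checked after extending scalars to $K$. Let $\mathfrak m$ be the kernel of the multiplication map $K\otimes_kK\to K$, with scalars acting through the first factor. Dividing a unit by its image under that map identifies $(Q_K)_K$ with the $K$-group $1+\mathfrak m$. Write $1\otimes\theta=(\theta\otimes1)(1+x)$, where $x\in\mathfrak m$, so that $x^q=0$ for some power $q$ of $p$. Our curve becomes
\[\AH((1+x)\theta z)/\AH(\theta z)=\sum_{j<q} e_j(\theta z)x^j,\]
which is algebraic by Lemma \ref{artinhasse}.

Hence $\WW_K\subseteq\Al(Q_K)$. The tangent vector of $[\theta]$ is the class of $\theta$ in $K/k$, so equality holds by part (ii). The last assertion follows because $Q_K$ is a closed subgroup of $Q_{K'}$ when $K\subseteq K'$.
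\end{proof}

\section{Definition and classification of $C$}\label{defnc}

Let $C$ be a smooth connected commutative $k$-group whose maximal torus $T$ is split. Let $Y$ be the cocharacter lattice of $T$, and $U:=C/T$. Over $\kp$ the group $C$ is the direct product of $T$ and a unipotent group \cite[IV, \S3, 1.1]{DG70}. So for large $K$ there is a unique retraction $C_K\to T_K$. By adjunction it gives the homomorphism $i_C:C\to\R_{K/k}(T_K)$ of \cite{CGP15}, which is the identity on $T$. Passing to quotients, we get
\[\delta_C:U\to\R_{K/k}(T_K)/T=Y\otimes Q_K.\]
We enlarge $K$ whenever convenient. Call $C$ \emph{$p$-torsion-free} if $C(k_s)$ has no element of order $p$.

\begin{lemma}\label{delta}
\begin{enumerate}
\item The group $C$ is the pull-back of $\R_{K/k}(T_K)\to Y\otimes Q_K$ along $\delta_C$. Every homomorphism from a smooth connected commutative unipotent group to $Y\otimes Q_K$ is of the form $\delta_C$.
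\item Homomorphisms $C\to C'$ correspond to pairs of homomorphisms $f:Y\to Y'$ and $g:U\to U'$ with $\delta_{C'}\circ g=(f\otimes1)\circ\delta_C$.
\item Put $Z:=(\ker\delta_C)^{\sm}$. Then $C$ is $p$-torsion-free if and only if $Z$ is trivial. It is pseudo-reductive if and only if $Z$ is finite, and this holds if and only if $\delta_C$ is injective on $\Al(U)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i). The map from $C$ to the pull-back is a morphism of extensions of $U$ by $T$, hence an isomorphism. For the pull-back along an arbitrary homomorphism, the projection to $\R_{K/k}(T_K)$ is the identity on $T$, so it is $i_C$.

(ii). A homomorphism respects the product decompositions over $\kp$. So it commutes with the retractions and gives such a pair. Conversely, a pair induces a map of pull-backs.

(iii). The group $\ker i_C$ maps isomorphically onto $\ker\delta_C$, so it is unipotent. By adjunction, every homomorphism from a unipotent group to $\R_{K/k}(T_K)$ is trivial. Thus $\ker i_C$ is the largest unipotent subgroup of $C$, and $C$ is pseudo-reductive if and only if $Z^\circ$ is trivial. Since $T(K\otimes_kk_s)$ has no $p$-torsion, $Z(k_s)$ identifies with the $p$-primary torsion subgroup of $C(k_s)$. Finally, any curve killed by $\delta_C$ lies on $Z^\circ$. So the kernel of $\delta_C$ on $\Al(U)$ is $\Al(Z^\circ)$, which by Proposition \ref{curves}(i) vanishes only if $Z^\circ$ is trivial.
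\end{proof}

By Proposition \ref{curves}(iii) we have $\Al(Y\otimes Q_K)=Y\otimes\WW_K$. So $C$ has an invariant
\[N(C):=\delta_C(\Al(U))\subseteq Y\otimes\WW,\]
which is a finitely generated $\Er$-submodule. If $C$ is pseudo-reductive, then $N(C)\cong\Al(U)$. Here is the construction in the opposite direction.

\begin{defn}\label{defnCN}
Let $Y$ be a lattice, that is, a free abelian group of finite rank. Let $N\subseteq Y\otimes\WW$ be the submodule generated by elements $c_1,\dots,c_m$. Choose $K$ and $n$ such that all $c_j$ lie in $Y\otimes\WW_K$ and $K^{p^n}\subseteq k$. The sum of the $\varphi_{c_j}$ is an algebraic homomorphism from $\hat W_n^m$ to the completion of $Y\otimes Q_K$. Let $P\subseteq W_n^m\times(Y\otimes Q_K)$ be the closure of its graph, and $\psi:P\to Y\otimes Q_K$ the projection. Put
\[U_N:=P/(\ker\psi)^{\sm},\]
and let $C_N$ be the pull-back of $Y\otimes\R_{K/k}(\Gm)$ along the induced map $U_N\to Y\otimes Q_K$.
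\end{defn}

A morphism of such pairs $(Y,N)\to(Y',N')$ is a homomorphism $f:Y\to Y'$ with $(f\otimes1)(N)\subseteq N'$.

\begin{prop}\label{torsionfree}
The functor $C\mapsto(Y,N(C))$ is an equivalence from the category of $p$-torsion-free pseudo-split commutative pseudo-reductive $k$-groups to the category of pairs $(Y,N)$. It takes $C_N$ to $(Y,N)$.
\end{prop}

\begin{proof}
We first examine $C_N$. By Lemma \ref{graph}, $P$ is a smooth connected unipotent group, \'etale over $W_n^m$. So $\Al(P)\cong\Al(W_n^m)$. By Proposition \ref{curves}(ii), this module is generated by the $m$ copies of $\gamma_n$, which $\psi$ sends to $c_1,\dots,c_m$. The map $P\to U_N$ is smooth and surjective. By Proposition \ref{curves} again, $\Al(P)\to\Al(U_N)$ is surjective, whence $N(C_N)=N$. Also $P(k_s)\to U_N(k_s)$ is surjective, so the kernel of $U_N\to Y\otimes Q_K$ has no non-trivial $k_s$-point. By Lemma \ref{delta}(iii), $C_N$ is $p$-torsion-free and pseudo-reductive.

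Next, let $(f,g)$ be a homomorphism $C\to C'$ with $f=0$. Then $g(U)$ is a smooth connected subgroup of $\ker\delta_{C'}$, so $g=0$. Thus the functor is faithful.

To see that it is full, let $f$ be a morphism $(Y,N(C))\to(Y',N(C'))$. Consider the closed subgroup of $U\times U'$ defined by
\[(f\otimes1)\delta_C(u)=\delta_{C'}(u'),\]
and let $H$ be the identity component of its largest smooth subgroup. Any curve on the former group lies on $H$. Therefore
\[\Al(H)=\{(c,c')\in\Al(U)\times\Al(U')\mid(f\otimes1)\delta_C(c)=\delta_{C'}(c')\}.\]
The map $\delta_{C'}$ is injective on $\Al(U')$, and its image contains $(f\otimes1)(N(C))$. So $\Al(H)\to\Al(U)$ is bijective. By Proposition \ref{curves}(i), $H\to U$ is bijective on Lie algebras, hence is an \'etale isogeny. Its kernel is an \'etale subgroup of $\ker\delta_{C'}$, which is trivial because $C'$ is $p$-torsion-free. Thus $H$ is the graph of a homomorphism $g:U\to U'$, and $(f,g)$ is the required map.
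\end{proof}

In particular, $C_N$ and $U_N$ do not depend on the choices made, up to canonical isomorphism, and they are functorial in $(Y,N)$.

To restore the $p$-torsion we recall the theory of \'etale isogenies; see \cite{Ser60}. For a smooth connected commutative unipotent $k$-group $U_0$, put
\[\Xi(U_0):=\Ext^1\bigl((U_0)_{\bar k},\Q_p/\Z_p\bigr).\]
By Artin--Schreier--Witt theory, this is the cokernel of Frobenius minus the identity on the classical Dieudonn\'e module of $(U_0)_{\bar k}$. For instance, it is isomorphic to $\bar k^d$ when $(U_0)_{\bar k}\cong\Ga^d$. We use the following.
\begin{itemize}
\item[(E)] \'Etale isogenies $\pi:U\to U_0$, with $U$ connected and commutative, correspond bijectively to finite Galois-stable subgroups $\Pi\subseteq\Xi(U_0)$, via $\Pi=\ker\pi^*$. Given a second such isogeny $U'\to U_0'$, a homomorphism $g:U_0\to U_0'$ lifts to $U\to U'$ if and only if $g^*\Pi'\subseteq\Pi$, and the lift is unique.
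\end{itemize}
Indeed, we have $\Hom(U_0,\Q_p/\Z_p)=0$. So over $\bar k$ an extension of $U_0$ by a finite abelian $p$-group amounts to a homomorphism from the dual of that group to $\Xi(U_0)$. The extension is connected exactly when this homomorphism is injective, and $g$ lifts exactly when the pull-back of $U'$ to $U$ splits. One passes from $\bar k$ to $k_s$ by the invariance of \'etale covers under purely inseparable base change, and then to $k$ by Galois descent.

\begin{defn}\label{datum}
A \emph{datum} over $k$ is a triple $(Y,N,\Pi)$, where
\begin{enumerate}
\item $Y$ is a lattice;
\item $N$ is a finitely generated $\Er$-submodule of $Y\otimes\WW$;
\item $\Pi$ is a finite Galois-stable subgroup of $\Xi(U_N)$.
\end{enumerate}
A morphism $(Y,N,\Pi)\to(Y',N',\Pi')$ is a morphism $(Y,N)\to(Y',N')$ such that the induced map $\Xi(U_{N'})\to\Xi(U_N)$ takes $\Pi'$ into $\Pi$.

The \emph{group of the datum} is $U\times_{U_N}C_N$, where $U\to U_N$ is the \'etale isogeny corresponding to $\Pi$.
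\end{defn}

\begin{theorem}\label{main}
Let $k$ be any field of characteristic $p>0$.
\begin{enumerate}
\item Taking the group of a datum is an equivalence from the category of data over $k$ to the category of pseudo-split commutative pseudo-reductive $k$-groups. The group is $p$-torsion-free if and only if $\Pi=0$.
\item The category of all commutative pseudo-reductive $k$-groups is equivalent to the category of data $(Y,N,\Pi)$ over $k_s$, equipped with a continuous action of $\Gal(k_s/k)$ on $Y$ for which $N$ and $\Pi$ are stable, and with equivariant morphisms.
\end{enumerate}
\end{theorem}

In (ii), the Galois group acts diagonally on $Y\otimes\WW$. If $N$ is stable, then it acts semilinearly on $U_N$, by Proposition \ref{torsionfree}, and so it acts on $\Xi(U_N)$.

\begin{proof}
(i). Let $C$ be the group of a datum, and $\pi:U\to U_N$ the corresponding isogeny. Then $\delta_C=\delta_{C_N}\circ\pi$, so $(\ker\delta_C)^{\sm}=\ker\pi$. By Lemma \ref{delta}(iii), $C$ is pseudo-reductive, and it is $p$-torsion-free exactly when $\Pi=0$.

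Conversely, let $C$ be pseudo-split, commutative and pseudo-reductive, with $U=C/T$. Then $Z:=(\ker\delta_C)^{\sm}$ is finite \'etale, and $\delta_C$ factors through a map $\delta_0:U/Z\to Y\otimes Q_K$ whose kernel has no non-trivial $k_s$-point. So $\delta_0$ defines a $p$-torsion-free group. By Proposition \ref{torsionfree} this group is $C_N$, where $N=N(C)$. By (E), the isogeny $U\to U/Z=U_N$ corresponds to a subgroup $\Pi$, and $C$ is the group of $(Y,N,\Pi)$.

A homomorphism $(f,g):C\to C'$ takes $Z$ into $Z'$. So it amounts to a homomorphism $C_N\to C_{N'}$, together with a lift to $U\to U'$ of the induced map $U_N\to U_{N'}$. By Proposition \ref{torsionfree} and (E), this is the same as a morphism of data.

(ii). Pseudo-reductivity is insensitive to separable extension of the ground field \cite[Prop.~1.1.9]{CGP15}. So a commutative pseudo-reductive $k$-group gives a datum over $k_s$ with Galois action.

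Conversely, let $C$ be the $k_s$-group of a datum with Galois action. By (i), each $\sigma\in\Gal(k_s/k)$ lifts to a unique $\sigma$-semilinear automorphism $s_\sigma$ of $C$ inducing the given action on $Y$. By uniqueness, $s_\sigma s_\tau=s_{\sigma\tau}$. Choose a finite Galois extension $l/k$ such that $\Gal(k_s/l)$ acts trivially on $Y$ and $C$ descends to a pseudo-split $l$-group. By uniqueness again, the $s_\sigma$ with $\sigma\in\Gal(k_s/l)$ are those defined by this $l$-structure. The descent datum is therefore continuous, and it is effective because $C$ is affine. Finally, a homomorphism is determined by its effect on $Y$, so it descends to $k$ if and only if that effect is equivariant.
\end{proof}

For example, $\R_{K/k}(\Gm)$ has datum $(\Z,\WW_K,0)$. Given a datum $(Y,N,\Pi)$ over $k$ and $\lambda\in X:=\Hom(Y,\Z)$, we have a submodule $\lambda(N)\subseteq\WW$. Define
\[k(\lambda):=\text{the smallest field $K$ such that }\lambda(N)\subseteq W(K)/W(k).\]
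Concretely, take representatives $w_1,\dots,w_m\in Y\otimes W(\kp)$ of generators of $N$. Then $k(\lambda)$ is generated over $k$ by the Witt components of $\lambda(w_1),\dots,\lambda(w_m)$. Call $N$ \emph{saturated} if $N\cap\bV(Y\otimes\WW)=\bV N$.

\begin{cor}\label{invariants}
Let $C$ be the group of a datum $(Y,N,\Pi)$ over $k$.
\begin{enumerate}
\item We have $\dim C=\rk Y+\dim_kN/\bV N$.
\item A character $\lambda$ of $T$ extends to a homomorphism $C\to\R_{K/k}(\Gm)$ if and only if $k(\lambda)\subseteq K$. The minimal field of definition of the geometric unipotent radical of $C$ is the compositum of the $k(\lambda)$.
\item The map $i_C$ is a closed immersion (that is, $C$ is of minimal type) if and only if $\Pi=0$ and $N$ is saturated.
\end{enumerate}
\end{cor}

\begin{proof}
By Proposition \ref{curves}(i), $N/\bV N=\Lie(U)$, giving (i). The first claim in (ii) follows from Theorem \ref{main} and Proposition \ref{curves}(iii). The geometric unipotent radical is defined over $K$ if and only if $C_K$ retracts onto $T_K$, which means that all characters of $T_K$ extend to $C_K$. This gives the second claim. For (iii), the group $\ker\delta_C$ has no non-trivial $k_s$-point if and only if $\Pi=0$, and it has zero Lie algebra if and only if $N$ is saturated.
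\end{proof}

\begin{examples}\label{examples}
(i). \emph{Exponent one.} Suppose $K^p\subseteq k$, and let $1,\theta_1,\dots,\theta_e$ be a $k$-basis of $K$. Then $Q_K$ is killed by $p$, and so is $U_N$ for any $N\subseteq Y\otimes\WW_K$. As in the proof of Proposition \ref{curves}, it follows that $\WW_K$ is a free $\Lambda$-module, with basis $[\theta_1],\dots,[\theta_e]$, and that $N$ is free of rank $d=\dim U_N$. So for $Y=\Z^r$, the groups $C_N$ of dimension $r+d$ are given by the $d\times re$ matrices over $\Lambda$ with left linearly independent rows. Two matrices give isomorphic groups exactly when they differ by the action of $\GL_d(\Lambda)\times\GL_r(\Z)$. The entries are arbitrary sequences satisfying a recurrence \eqref{recurrence}.

(ii). \emph{Dimension two.} Let $C$ be a pseudo-split commutative pseudo-reductive group of dimension $2$ which is not a torus. Then $Y=\Z$, and $U$ has dimension $1$, so is killed by $p$. Hence $C$ is classified by a non-zero element $w\in\WW\cap(W(k^{1/p})/W(k))$, up to multiplication by $\Lambda^\times$, together with a finite Galois-stable subgroup of $\Xi(U_{\Lambda w})\cong\bar k$. All such pairs occur.

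For instance, take $p=2$ and $K=k(\theta)$ of degree $2$. Then $w=[\theta]$ gives $\R_{K/k}(\Gm)$. The elements $w=\bV[a\theta]$, for $a\in k^\times$, give groups which are not of minimal type. Two of these are isomorphic exactly when $\Lambda\bV[a]=\Lambda\bV[a']$, that is, when $a/a'$ is a square.

(iii). \emph{Cartan subgroups in type $BC_n$.} Let $k$ be imperfect of characteristic $2$, and let $S$ be a non-zero $kK^2$-subspace of $K$. Let $\Theta$ be the set of ratios of non-zero elements of $S$, and let $S^*_{K/k}$ be the Zariski closure in $\R_{K/k}(\Gm)$ of the group generated by $\Theta$. The Cartan subgroups listed in \cite[\S4]{BRSS24} are products of groups of this form. We claim that $N(S^*_{K/k})$ is the smallest saturated finitely generated submodule of $\WW_K$ containing $[\theta]$ for all $\theta\in\Theta$.

By Corollary \ref{invariants}, such submodules correspond, preserving inclusions, to smooth connected subgroups $H$ between $\Gm$ and $\R_{K/k}(\Gm)$. The group $S^*_{K/k}$ is the smallest $H$ containing all the curves $1-\theta z$ with $\theta\in\Theta$. Since
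\[(1-\theta z)^{-1}=\prod_{m\text{ odd}}\AH(\theta^mz^m)^{1/m},\]
(C4) shows that $H$ contains this curve if and only if $[\theta^m]\in N(H)$ for all odd $m$. As $S$ is a $K^2$-space, $\Theta$ is closed under odd powers, and the claim follows.
\end{examples}

Totaro shows that not every wound commutative unipotent group is the quotient $C/T$ of a commutative pseudo-reductive group \cite[\S9]{Tot13}. The obstruction disappears on an \'etale cover.

\begin{cor}
Let $k$ be imperfect and $U$ a smooth connected commutative unipotent $k$-group. Then there is a pseudo-split commutative pseudo-reductive group $C$ with an \'etale isogeny $C/T\to U$.
\end{cor}

\begin{proof}
Embed $U$ in $W_n^m$ over a finite purely inseparable extension, and compose with a power of the Frobenius map. This gives a $k$-homomorphism $U\to W_n^m$ with finite kernel. Take $t\in k\setminus k^p$, and put $\theta=t^{1/p^n}$ and $K=k(\theta)$. The curves $\bF^i[\theta]$ with $0\leq i<n$ have linearly independent tangent vectors in $K/k$. So Lemma \ref{graph}, applied to $\varphi_{[\theta]}$, gives an \'etale isogeny $P\to W_n$ and a map $P\to Q_K$ with finite kernel. The identity component of $U\times_{W_n^m}P^m$ is \'etale over $U$ and maps to $Q_K^m$ with finite kernel. Now use Lemma \ref{delta}.
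\end{proof}

\section{Root data for pseudo-split groups}\label{rootdata}

In this section $p\geq5$. Let $G$ be a pseudo-reductive $k$-group with a split maximal torus $T$. Then $(G,T)$ has a root datum, which is that of the maximal reductive quotient of $G_{\bar k}$ \cite[Thm.~2.3.10]{CGP15}. The centraliser $C$ of $T$ is commutative and pseudo-reductive \cite[Prop.~1.2.4]{CGP15}, so it has a datum $(Y,N,\Pi)$. Split maximal tori are $G(k)$-conjugate \cite[Thm.~C.2.3]{CGP15}. Up to isomorphism, these invariants therefore depend only on $G$.

\begin{defn}
An \emph{enriched root datum} over $k$ consists of a reduced root datum $(X,\Phi,Y,\Phi^\vee)$ and a datum $(Y,N,\Pi)$ over $k$ on the same lattice $Y$, such that for each $a\in\Phi$ the coroot $a^\vee:\Z\to Y$ is a morphism of data
\[(\Z,\WW_{k(a)},0)\to(Y,N,\Pi).\]
An isomorphism of enriched root data is an isomorphism of root data which is also an isomorphism of data.
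\end{defn}

When $\Pi=0$, the condition just says that $a^\vee\otimes[\theta]\in N$ for all $\theta\in k(a)$.

\begin{theorem}\label{chevalley}
Let $p\geq5$. The invariants above give a bijection between isomorphism classes of pseudo-split pseudo-reductive $k$-groups and isomorphism classes of enriched root data over $k$.
\end{theorem}

We recall the standard construction. Take finitely many finite extensions $k_i/k$, and absolutely simple simply connected $k_i$-groups $G_i$ with maximal tori $T_i$. Let $\bar T_i$ be the image of $T_i$ in the adjoint group. Take a commutative pseudo-reductive group $C$ and a factorisation
\begin{equation}\label{factor}
\prod\R_{k_i/k}(T_i)\to C\to\prod\R_{k_i/k}(\bar T_i)
\end{equation}
of the natural map. Then $C$ acts on $\prod\R_{k_i/k}(G_i)$, and the quotient
\begin{equation}\label{standard}
\Bigl(\prod\R_{k_i/k}(G_i)\rtimes C\Bigr)\Big/\prod\R_{k_i/k}(T_i)
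\end{equation}
by the antidiagonal central subgroup is pseudo-reductive, with Cartan subgroup $C$. For $p\geq5$, every pseudo-reductive group has this form, with $C$ any prescribed Cartan subgroup \cite[Prop.~1.4.3, Thm.~4.1.1, Prop.~4.1.4, Thm.~5.1.1]{CGP15}.

\begin{proof}[Proof of Theorem \ref{chevalley}]
Write $G$ in the form \eqref{standard}, with $C$ the centraliser of the split maximal torus $T$. The composite \eqref{factor} is an isogeny on maximal tori, so the maximal torus of each $\R_{k_i/k}(T_i)$ is split. This forces $k_i/k$ to be purely inseparable and $T_i$ to be split. The irreducible components $\Phi_i$ of $\Phi$ are the root systems of the $G_i$, and \eqref{factor} induces the coroots and roots of $G$ from those of the $G_i$. So each $a\in\Phi_i$ gives homomorphisms
\begin{equation}\label{rootmaps}
\R_{k_i/k}(\Gm)\to C\to\R_{k_i/k}(\Gm)
\end{equation}
extending $a^\vee$ and $a$. By Theorem \ref{main},
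\[2\WW_{k_i}=a(a^\vee\otimes\WW_{k_i})\subseteq a(N)\subseteq\WW_{k_i}.\]
Since $2$ acts invertibly on $\WW_{k_i}$, we get $k(a)=k_i$. Hence the invariants of $G$ form an enriched root datum.

This enriched root datum determines $C$, the fields $k_i$ and the split pairs $(G_i,T_i)$. It also determines \eqref{factor}, because by Theorem \ref{main} those maps are determined by their effect on cocharacters. So it determines $G$ up to isomorphism.

Conversely, take an enriched root datum, and let $C$ be the group of $(Y,N,\Pi)$. For $a,b\in\Phi$ we have $\langle b,a^\vee\rangle\WW_{k(a)}\subseteq b(N)$. A non-zero Cartan integer is prime to $p$, so $k(a)\subseteq k(b)$ whenever $\langle b,a^\vee\rangle\neq0$. Therefore $k(a)$ takes a constant value $k_i$ on each irreducible component $\Phi_i$.

Let $(G_i,T_i)$ be split and simply connected over $k_i$ with root system $\Phi_i$. The simple coroots identify $T_i$ with a power of $\Gm$, and the simple roots do the same for $\bar T_i$. Theorem \ref{main} and Corollary \ref{invariants}(ii) provide the maps \eqref{rootmaps} for the simple roots, and together these give homomorphisms as in \eqref{factor}. Their composite acts on cocharacters by the Cartan matrix, so it is the natural map, again by Theorem \ref{main}. The resulting group \eqref{standard} has Cartan subgroup $C$ and the given simple roots and coroots. It therefore has the given enriched root datum.
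\end{proof}

\begin{remark}
If $k$ is perfect, then $\WW=0$ and an enriched root datum is simply a root datum. In characteristics $2$ and $3$ there are non-standard groups, and we make no claim like Theorem \ref{chevalley}. Theorem \ref{main} still classifies the commutative group that enters the generalised standard presentations of \cite{CP16}.
\end{remark}

\section{Irreducible representations}\label{irreps}

Now let $p$ be arbitrary again. Let $G$ be a pseudo-reductive $k$-group with split maximal torus $T$, and let $C$ be the centraliser of $T$. There is a Levi subgroup $M$ of $G$ containing $T$ \cite[Thm.~3.4.6]{CGP15}; fix a positive system for it. By \cite[Thm.~1.2]{BS22}, the irreducible $G$-modules $L_G(\lambda)$ are indexed by the dominant weights $\lambda$, and
\begin{equation}\label{bs}
\dim L_G(\lambda)=\dim L_M(\lambda)\cdot\dim L_C(\lambda),
\end{equation}
where $L_C(\lambda)$ is the unique irreducible $C$-module of weight $\lambda$. That $L_C(\lambda)$ has the structure of a purely inseparable extension of $k$ is known; see \cite{BS24}, which describes it in terms of the Conrad--Prasad data of $G$. The classification gives generators for this field in all cases.

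\begin{theorem}\label{dimension}
Let $(Y,N,\Pi)$ be the datum of $C$, and let $w_1,\dots,w_m\in Y\otimes W(\kp)$ represent generators of $N$. Then $L_C(\lambda)$ identifies with the field $k(\lambda)$ generated over $k$ by the Witt components of $\lambda(w_1),\dots,\lambda(w_m)$. Hence, for $\lambda$ dominant,
\[\dim L_G(\lambda)=[k(\lambda):k]\cdot\dim L_M(\lambda).\]
\end{theorem}

\begin{proof}
Put $K=k(\lambda)$. By Corollary \ref{invariants}(ii), $\lambda$ extends to a homomorphism $\chi:C\to\R_{K/k}(\Gm)$. This makes $K$ into a $C$-module of weight $\lambda$.

As in the proof of \cite[Thm.~4.2]{BRSS24}, we use that multiplication in $K$ commutes with $C$. If $S$ is the submodule generated by $1$, then the submodule generated by any $s\in K$ is $sS$. Taking $s\in S$ shows that $S$ is a $k$-subalgebra of $K$, hence a subfield. Moreover $\chi$ factors through $\R_{S/k}(\Gm)$, so $S=K$ by Corollary \ref{invariants}(ii). Thus every non-zero element generates $K$, and $K\cong L_C(\lambda)$. Now apply \eqref{bs}.
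\end{proof}

\begin{remarks}
(i). Suppose $C=C_1\times\dots\times C_r$, where $C_i$ has rank one and its geometric unipotent radical has minimal field of definition $k_i$. Then $N=\bigoplus N_i$ and $\lambda(N)=\sum\lambda_iN_i$. Integers prime to $p$ act invertibly on $N_i$, while $p^e=\bV^e\bF^e$ shifts Witt components and raises them to the power $p^e$. So $k(\lambda)$ is the compositum of the fields $k\cdot k_i^{p^{e_i}}$ over those $i$ with $\lambda_i\neq0$, where $p^{e_i}$ is the largest power of $p$ dividing $\lambda_i$. This recovers \cite[Thm.~4.2]{BRSS24}.

(ii). The higher Witt components cannot be ignored. Let $t_0,\dots,t_{r-1}$ be $p$-independent elements of $k$, take $Y=\Z$, and let $N$ be generated by $\sum_i\bV^i[t_i^{1/p}]$. Then $C_N$ has dimension $2$, by Corollary \ref{invariants}(i), whereas $L_{C_N}(\lambda)$ has dimension $p^r$ for every $\lambda$ prime to $p$.
\end{remarks}

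\end{document}
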